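\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}[lemma]{Question}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Orth}{\mathrm O}
\newcommand{\tO}{\widetilde{\mathrm O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\title{Orthogonal groups of indefinite lattices -- generators in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The modular groups of Enriques and $K3$ surfaces are groups of isometries of indefinite lattices. Dutour Sikiri\'c and Hulek gave an algorithm which finds generators of such orthogonal groups, and left its complexity open. We show that in signature $(r,s)$ with $r,s\geq 2$ and $r+s\geq 5$ this problem is equivalent to factoring integers. With a factoring oracle, generators of the orthogonal group, the stable orthogonal group and the groups in between can be found in expected polynomial time, even when the rank is part of the input. In every other indefinite signature, generating sets of polynomial size need not exist. We also prove, in the first range of signatures, that the orthogonal group of a form of height $H$ in $n$ variables is generated by matrices with entries at most $(nH)^{Cn}$. The linear growth of this exponent is optimal.
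\end{abstract}

\section{Introduction}

Every moduli space of numerically polarized Enriques surfaces is open in the quotient of a type IV domain by a group $\Gamma^+_h$ with
\[
\tO^+(N)\subset\Gamma_h^+\subset\Orth^+(N),\qquad N=U+U(2)+E_8(-2).
\]
For a lattice $L$ we write $\tO(L)$ for the kernel of the action of $\Orth(L)$ on $D(L)=L^\vee/L$. The sign $+$ indicates real spinor norm $1$. Dutour Sikiri\'c and Hulek \cite{DH} proved that the groups $\Gamma_h^+$ fall into $87$ conjugacy classes and determined their Tits buildings. With other lattices in place of $N$, groups of this kind govern the moduli of $K3$ surfaces and of hyperk\"ahler manifolds.

Such a group is given implicitly, by a Gram matrix and a subgroup of $\Orth(D(L))$. To compute with it one needs generators. For $\Orth(L)$ this is the first problem treated in \cite[Section 4]{DH}. It is solved there by a recursion to hyperbolic lattices, where perfect forms are enumerated, and no bound on the running time is claimed. That the problem is solvable in principle goes back to Siegel \cite{Sie} and to Grunewald and Segal \cite{GS}. The best general bound we know of comes from the estimates of Li and Margulis \cite{LM}. It is exponential in the length of the input, even for fixed rank.

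\begin{question}
Can generators of $\Orth(L)$ and of the modular groups inside it be found in polynomial time?
\end{question}

All our lattices are integral and non-degenerate, and may be even or odd. We say that $L$ has \emph{higher rank} if its signature $(r,s)$ satisfies
\[
r,s\geq 2,\qquad n=r+s\geq 5.
\]
This covers all modular varieties attached to lattices of signature $(2,s)$ with $s\geq3$. Our algorithms are randomized and may call an oracle which factors integers. Their output is always correct. \emph{Polynomial time} means that the expected running time is bounded by one polynomial in the bit length of the input, for all $n$ at once.

Theorem \ref{teo:main} gives a positive answer for every lattice of higher rank. It treats $\Orth(L)$, $\tO(L)$ and every intermediate group which is given by generators of its image on $D(L)$. Nothing is assumed about the local structure of $L$ or about hyperbolic summands. By \cite{Sh} the problem can therefore be solved in quantum polynomial time. One may then ask whether the two restrictions are needed.

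\begin{question}
Can one avoid factoring? What happens in the other indefinite signatures?
\end{question}

In Theorem \ref{teo:factor} we show that, in each signature of higher rank, generators of $\Orth(L)$ can be used to factor integers. So the two problems are equivalent. In Theorem \ref{teo:other} we show that in every remaining indefinite signature the output itself cannot have polynomial size. In particular, a method which lists generators for arbitrary hyperbolic lattices on its way cannot be polynomial.

The last question is classical and does not involve algorithms.

\begin{question}
If the entries of the Gram matrix are bounded by $H$, how small can the generators be chosen?
\end{question}

Li and Margulis obtain a bound of the shape $C_nH^{P(n)}$, where $P$ is a polynomial of high degree. For higher rank, Theorem \ref{teo:height} gives $(nH)^{Cn}$ with an absolute constant $C$. By Theorem \ref{teo:heightlower} the exponent of $H$ must in general be at least $n/4$.

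The proofs use no reduction theory of indefinite forms. They rest on two known results about spin groups, quoted in Theorem \ref{teo:known}. We make no attempt to optimize constants, and we do not treat the enumeration of orbits, which is the other topic of \cite[Section 4]{DH}. The origin of the ideas used is discussed in Subsection \ref{subsec:earlier}.

\section{Construction of the generators}\label{sec:construction}

\subsection{Some basic facts and transvections}

In Sections \ref{sec:construction} and \ref{sec:algorithms} the lattice $L$ has higher rank, and all implied constants are absolute. We put
\[
V=L\otimes\QQ,\qquad q(x)=x^2/2,\qquad \Delta=|\det L|,\qquad M=2\Delta,
\]
and let $S$ be the set of primes dividing $M$. A subscript $p$ denotes completion at $p$. The reflection in $y$ is $\sigma_y$. Over $\QQ$ or $\QQ_p$ we set $\Theta=(\det,\theta)$, where $\theta$ is the spinor norm with $\theta(\sigma_y)=-q(y)$. The kernel of $\Theta$ is the image of the spin group under its projection $\pi$. Over $\QQ_p$ the map $\Theta$ takes at most $16$ values.

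By Meyer's theorem $L$ contains a primitive isotropic vector $e$. Write $(e,L)=d\ZZ$, so that $d\mid\Delta$. Choose $z\in L$ with $(e,z)=d$ and put $f=z/d-q(z)e/d^2$. Then $f^2=0$ and $(e,f)=1$. Let
\[
W=\langle e,f\rangle^\perp\subset V,\qquad K=L\cap W,\qquad L'=\ZZ e+\ZZ f+K,
\]
and fix a basis $(k_i)$ of $K$. We have $2d^2f\in L$, and the projection to $W$ maps $2d^2L$ into $K$. Together with $ML^\vee\subset L$ this gives
\begin{equation}\label{eq:compare}
M^2L\subset L'\subset M^{-2}L,\qquad M^5K^\vee\subset K.
\end{equation}
In particular $(w,K_p)$ contains $M^5$ for every primitive $w\in K_p$.

Let $x\wedge y$ be the endomorphism $z\mapsto(z,x)y-(z,y)x$. For $x\in W$ we have the Eichler transvections $u(x)=\exp(e\wedge x)$ and $v(x)=\exp(f\wedge x)$, which are additive in $x$. Explicitly,
\begin{equation}\label{eq:u}
u(x):\quad e\mapsto e,\qquad f\mapsto f+x-q(x)e,\qquad w\mapsto w-(w,x)e\quad(w\in W).
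\end{equation}
By \eqref{eq:compare}, as endomorphisms of $L_p$,
\begin{equation}\label{eq:est}
\begin{aligned}
u(x),v(x)&\equiv1\bmod M^{j-4}&&\text{for }x\in M^jK_p,\ j\geq4,\\
u(x),v(x)&\in M^{-2b-5}\,\mathrm{End}(L_p)&&\text{for }x\in M^{-b}K_p,\ b\geq0.
\end{aligned}
\end{equation}

A \emph{word} $\omega$ is a formal product of symbols $u(x)$ and $v(x)$ with parameters in $W$ or in $W_p$. It has \emph{depth} at most $b$ at $p$ if its parameters lie in $M^{-b}K_p$. Both $u$ and $v$ lift uniquely to algebraic homomorphisms into the spin group. So a word defines an element $\tilde\omega$ of the spin group, as well as an isometry, which we again call $\omega$.

Let $\tau$ interchange $e$ and $f$, and let $t(\lambda)$ send $e,f$ to $\lambda e,\lambda^{-1}f$, both maps being trivial on $W$. Then
\begin{equation}\label{eq:conj}
\tau u(x)\tau=v(x),\quad t(\lambda)u(x)=u(\lambda x)t(\lambda),\quad t(\lambda)v(x)=v(x/\lambda)t(\lambda).
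\end{equation}
For anisotropic $w\in W$ let $\nu(w)$ be the word $u(w)v(w/q(w))u(w)$. Then
\begin{equation}\label{eq:nu}
\nu(w)=\sigma_w\sigma_{q(w)e+f},\qquad \nu(\mu w)\nu(w)=t(\mu^2),\qquad \tilde\nu(w)^2=-1.
\end{equation}
The first two identities follow from \eqref{eq:u}. The third holds because orthogonal vectors anticommute in the Clifford algebra.

\begin{lemma}\label{lem:move}
Let $p$ be a prime and let $y$ be primitive in $L'_p$. There is a word $\omega$ of length $2$ and depth at most $6$ such that
\[
\omega y=\alpha e+\beta f,\qquad 2\beta\in\ZZ_p,\qquad M^6\in\beta\ZZ_p.
\]
If $y\in V$, then $\omega$ can be taken rational and found in polynomial time.
\end{lemma}

\begin{proof}
Write $y=\alpha_0e+\beta_0f+w$. The coefficient of $f$ in $v(x)y$ is $\beta_0-(w,x)-\alpha_0q(x)$. Let $x$ run through $0$, $\pm k_i$ and $\pm(k_i+k_j)$. The resulting coefficients generate a fractional ideal which contains $\beta_0$, $2(w,K_p)$ and $2\alpha_0(K_p,K_p)$. Since $y$ is primitive, this ideal contains $2M^5$. Choose $x$ whose coefficient $\beta$ generates the ideal, and take $\omega=u(-(w+\alpha_0x)/\beta)\,v(x)$.
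\end{proof}

If $y$ is anisotropic, then the lemma gives
\begin{equation}\label{eq:refl}
\sigma_y=\omega^{-1}\,t(-q(y)/\beta^2)\,\tau\,\omega.
\end{equation}
By \eqref{eq:conj}, a product $g$ of $m$ reflections can therefore be put into a \emph{normal form}
\[
g=\omega\,t(\lambda)\tau^i,\qquad \Theta(g)=((-1)^i,\lambda),
\]
with $i\in\{0,1\}$ and a word $\omega$ of length $4m$. For rational reflections this takes polynomial time.

\subsection{The group generated by the transvections}

Let $E\subset\Spin(V)$ be generated by $\tilde u(M^5K)$ and $\tilde v(M^5K)$. Let $E_p\subset\Spin(V_p)$ be the closed subgroup generated by $\tilde u(M^5K_p)$ and $\tilde v(M^5K_p)$. By \eqref{eq:est} we have $\pi(E_p)\subset\tO(L_p)$, so $E_p$ is compact. For $p\in S$ we put
\[
G_p=\{g\in\Orth(L_p)\mid g\equiv1\bmod M^{81}\}.
\]

\begin{lemma}\label{lem:level}
(i) If $p\notin S$, then $E_p=\pi^{-1}(\Orth(L_p))$, and the spinor norms of $\Orth(L_p)$ are represented by units.

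(ii) If $p\in S$, then $G_p\subset\pi(E_p)$.
\end{lemma}

\begin{proof}
(i) Here $p$ is odd and $L_p=L'_p$ is unimodular. So $\Orth(L_p)$ is generated by reflections in vectors of unit norm \cite[92:4]{OM}. By \eqref{eq:refl} every element has a normal form with $\tilde\omega\in E_p$ and $\lambda\in\ZZ_p^*$. On the kernel of $\Theta$ we have $i=0$ and $\lambda=\mu^2$. Now \eqref{eq:nu}, applied to some $w\in K_p$ of unit norm, shows that $t(\mu^2)\in\pi(E_p)$ and $-1\in E_p$.

(ii) Let $\mathfrak g$ be the module of skew-adjoint endomorphisms of $L_p$. If $(b_i)$ and $(b_i^*)$ are dual bases of $L$ and $L^\vee$, then $X=\frac12\sum b_i^*\wedge Xb_i$ for $X\in\mathfrak g$. Hence $M^5\mathfrak g\subset\bigwedge^2L'_p$. Let $\mathfrak n$ be the set of all $e\wedge x$ and $f\wedge x$ with $x\in M^5K_p$. It is contained in $M\mathfrak g$. We have
\[
[e\wedge x,f\wedge y]=x\wedge y+(x,y)\,e\wedge f.
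\]
Symmetrizing in $x$ and $y$, we see that the additive group generated by $\mathfrak n$ and its brackets contains $M^{16}\ZZ_p\,e\wedge f$. It then contains $M^{16}\bigwedge^2L'_p$, and so it contains $M^{21}\mathfrak g$.

Let $Y,Y'\in\mathfrak n$ and $\alpha,\beta\in M^{30}\ZZ_p$. Modulo $\alpha\beta M^{30}$, the element $\exp(\alpha\beta Y)$ equals $1+\alpha\beta Y$, and the commutator of $\exp(\alpha Y)$ and $\exp(\beta Y')$ equals $1+\alpha\beta[Y,Y']$. Multiply such elements and put $\gamma=\alpha\beta M^{21}$. We find that for all $X\in\mathfrak g$ and $0\neq\gamma\in M^{81}\ZZ_p$ the group $\pi(E_p)$ contains an element congruent to $1+\gamma X$ modulo $p\gamma$. Every isometry $g\equiv1\bmod\gamma$ satisfies such a congruence, with $X=\gamma^{-1}\log g$. Since $\pi(E_p)$ is closed, successive approximation proves the claim.
\end{proof}

The following known result is the only place where $r,s\geq2$ is used.

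\begin{theorem}\label{teo:known}
Let $V$ be a rational quadratic space of signature $(r,s)$ with $r,s\geq2$ and $r+s\geq5$.

(i) Arithmetic subgroups of the unipotent radicals of two opposite proper parabolic $\QQ$-subgroups generate an arithmetic subgroup of $\Spin(V)$.

(ii) Every arithmetic subgroup of $\Spin(V)$ is a congruence subgroup.
\end{theorem}

Part (i) is a case of the theorem of Raghunathan \cite{R2} and Venkataramana \cite{Ve}. For parabolic subgroups which are not minimal see \cite[Proposition 4.10]{BM}. In part (ii) the congruence kernel is central by \cite{R1}, because $V$ is isotropic. It is then trivial by \cite[Theorems 2 and 3]{PR}, because the real group $\Spin(r,s)$ is not simply connected.

Since $K$ is dense in $\prod_pK_p$, the closure of $E$ in the finite adelic spin group is $\prod_pE_p$. This product is open by Lemma \ref{lem:level}. By Theorem \ref{teo:known} the group $E$ is closed in the congruence topology of $\Spin(V)$. Therefore
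\begin{equation}\label{eq:E}
E=\Spin(V)\cap\prod_pE_p.
\end{equation}
In particular, we shall not need an effective version of Theorem \ref{teo:known}.

\subsection{Gluing local words}

\begin{lemma}\label{lem:glue}
For each $p\in S$ let $\omega_p$ be a word over $\QQ_p$ of length at most $m$ and depth at most $b$, where $m,b\geq1$. There is a word $\omega$ of length $2m$ with parameters in $M^{-b}K$ such that
\[
\tilde\omega\in E_p\tilde\omega_p\quad(p\in S),\qquad \tilde\omega\in E_p\quad(p\notin S).
\]
The coordinates of its parameters have absolute value at most $M^{O(mb)}$. If the $\omega_p$ are rational, then $\omega$ can be found in polynomial time.
\end{lemma}

\begin{proof}
After inserting zero parameters, all the $\omega_p$ have the shape $uvuv\cdots$ and length $2m$. Let $x_{j,p}$ be their parameters and put $k=86+4m(2b+5)$. By the Chinese remainder theorem there are $x_j\in M^{-b}K$, with coordinates in $[0,M^k)$, such that
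\[
\delta_{j,p}=x_j-x_{j,p}\in M^kK_p\qquad(p\in S).
\]
These are the parameters of $\omega$. The claim for $p\notin S$ is clear.

For $p\in S$ the element $\tilde\omega\tilde\omega_p^{-1}$ is a product of factors $g\tilde u(\delta_{j,p})g^{-1}$ and $g\tilde v(\delta_{j,p})g^{-1}$, where $g$ is the value of an initial segment of $\omega_p$. Each factor is the square of the element $g'$ obtained by halving $\delta_{j,p}$. By \eqref{eq:est} and the choice of $k$ we have $\pi(g')\in G_p$. So $g'\in\pm E_p$ by Lemma \ref{lem:level}, and $g'^2\in E_p$. Finally, for rational words one can take $b$ bounded by their bit length.
\end{proof}

We say that $\omega$ is obtained by \emph{gluing} the $\omega_p$. From now on $\Gamma$ denotes $\Orth(L)$ or $\tO(L)$, and $\Gamma_p$ denotes $\Orth(L_p)$ or $\tO(L_p)$ accordingly. Thus $\Gamma=\Orth(V)\cap\prod_p\Gamma_p$.

The pairs $((-1)^i,\lambda)$, where $\lambda$ is a squarefree divisor of $M$ of either sign, form an $\FF_2$-vector space $\Sigma_0$ under multiplication modulo squares. Let $\Sigma\subset\Sigma_0$ consist of the pairs which lie in $\Theta(\Gamma_p)$ for all $p\in S$. By \emph{local data} for $\Gamma$ we mean the following.
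\begin{itemize}
\item For each $p\in S$, a set $\Omega_p$ of words over $\QQ_p$ which together with $G_p$ generate $\Gamma_p\cap\ker\Theta$. We require $\Omega_p$ to contain a word $\nu(w)^2$.
\item For each element $((-1)^i,\lambda)$ of a basis of $\Sigma$ and each $p\in S$, a word $\omega_p$ with $\omega_pt(\lambda)\tau^i\in\Gamma_p$.
\end{itemize}
The word $\nu(w)^2$ is trivial as an isometry. It is needed because \eqref{eq:E} is a statement about the spin group.

\begin{theorem}\label{teo:gen}
Given local data, $\Gamma$ is generated by the following elements:
\begin{itemize}
\item[(a)] the transvections $u(M^5k_j)$ and $v(M^5k_j)$;
\item[(b)] for each $p\in S$ and each word of $\Omega_p$, the result of gluing this word at $p$ to the empty word at the other primes of $S$;
\item[(c)] for each basis element $((-1)^i,\lambda)$ of $\Sigma$, the isometry $\omega t(\lambda)\tau^i$, where $\omega$ is obtained by gluing the corresponding $\omega_p$.
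\end{itemize}
\end{theorem}

\begin{proof}
We have $\pi(E_p)\subset\Gamma_p$ for all $p$, and $t(\lambda)$ and $\tau$ preserve $L_p$ for $p\notin S$. So all these elements lie in $\Gamma$.

Let $E'\subset\Spin(V)$ be generated by the values of the words (a) and (b). Its adelic closure contains $\prod_pE_p$. By Lemma \ref{lem:glue} it then contains the values of the words of $\Omega_p$, placed in the factor at $p$. These include $-1$, so together with $E_p$ they generate $\pi^{-1}(\Gamma_p)$. Hence the closure of $E'$ is $\prod_p\pi^{-1}(\Gamma_p)$. As $\prod_pE_p$ is open, this closure equals $E'\cdot\prod_pE_p$. Intersecting with $\Spin(V)$ and using \eqref{eq:E}, we obtain $\pi^{-1}(\Gamma)=E'E=E'$.

Thus (a) and (b) generate $\Gamma\cap\ker\Theta$. By Lemma \ref{lem:level}(i) we have $\Theta(\Gamma)\subset\Sigma$, and the elements (c) map to a basis of $\Sigma$.
\end{proof}

\subsection{The size of the generators}

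\begin{theorem}\label{teo:height}
There is an absolute constant $C$ with the following property. If $L$ has higher rank and the entries of its $n\times n$ Gram matrix are bounded by $H$, then $\Orth(L)$ is generated by matrices whose entries are bounded by $(nH)^{Cn}$.
\end{theorem}

\begin{proof}
Put $R=(nH)^n$, so that $M\leq2R$. By Cassels \cite{Ca} we can choose $e$ with coordinates at most $(3n^2H)^{(n-1)/2}$. Then $z$ and $f$ can be chosen with coordinates at most $R^{O(1)}$. The same holds for the basis $(k_i)$, since $K$ contains the projection of $2d^2L$, which spans $W$.

Fix $p\in S$. Call a normal form \emph{bounded} if its word has length and depth $O(1)$ and $\lambda^{\pm1}\in M^{-O(1)}\ZZ_p$. The group $\Orth(L_p)$ is generated by the reflections and the Eichler transformations which it contains. This is \cite[92:4]{OM} for odd $p$ and the theorem of O'Meara and Pollak \cite{OP} for $p=2$. Here an Eichler transformation is a map $\exp(y\wedge x)$ with $y^2=(y,x)=0$.

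These generators have bounded normal forms. Indeed, if $\sigma_y\in\Orth(L_p)$ with $y$ primitive in $L_p$, then $y^2$ divides $2(y,L_p)$ and hence $M$. So the claim follows from \eqref{eq:compare} and \eqref{eq:refl}. If $y$ is isotropic, then the word of Lemma \ref{lem:move} maps $y$ to a multiple of $f$. It therefore conjugates $\exp(y\wedge x)\in\Orth(L_p)$ to some $v(x')$. As $x'$ is the $W$-component of $v(x')e$, it lies in $M^{-O(1)}K_p$ by \eqref{eq:est}.

Every value of $\Theta$ on $\Orth(L_p)$ is attained by a product of at most $4$ generators. By Schreier's lemma the kernel is generated by products of at most $9$ generators and their inverses. All these products have bounded normal forms, by \eqref{eq:conj}. Choose $w$ among the $k_i$ and $k_i+k_j$ such that $w^2$ divides $M^6$ in $\ZZ_p$. With this $w$, formula \eqref{eq:nu} absorbs a bounded square factor of $\lambda$ into the word.

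We thus obtain local data, with $\Omega_p$ possibly infinite, in which all words have length and depth $O(1)$. By Lemma \ref{lem:glue}, each generator in Theorem \ref{teo:gen} is then a product of $O(1)$ matrices with entries at most $R^{O(1)}$.
\end{proof}

\section{Algorithms for the local data}\label{sec:algorithms}

It remains to compute $e$, and local data consisting of polynomially many rational words. We use freely that Gaussian elimination over $\QQ$, Hermite normal forms, LLL reduction and square roots modulo $p^k$ take polynomial time. We fix an orthogonal basis $z_1,\dots,z_n\in L$ of $V$.

\subsection{Finding an isotropic vector}

The method of this subsection is due to Simon \cite{Si}. We give the argument because we need a running time which depends on no hypothesis about primes.

\begin{lemma}\label{lem:iso}
An isotropic vector of $V$ can be found in polynomial time.
\end{lemma}

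\begin{proof}
Choose five of the $z_j$ which span an indefinite space $V_0$, and put $\delta=-\det V_0$. By Meyer's theorem $V_0$ is the sum of a hyperbolic plane and a ternary space $V_1$. After factoring $\delta$ we read off from Hilbert symbols the set $T$ of places where $V_1$ is anisotropic. It has even cardinality. We have $V_1\cong\delta\langle-a,-b,ab\rangle$ whenever the quaternion algebra $(a,b)$ ramifies exactly at $T$.

Let $a$ be the discriminant of $\QQ(\sqrt{-m})$, where $m$ is the product of the primes in $T$. Let $b_0$ be the first coefficient of a positive binary form of discriminant $a$. Then $(a,b_0)_p=1$ for $p\nmid a$. By genus theory the symbols $(a,b_0)_p$ for $p\mid a$ define a homomorphism from the class group onto the group of sign vectors with product $1$. Given the factorization of $a$, generators of the Sylow $2$-subgroup of the class group can be found in polynomial time \cite{La,BS}. Linear algebra over $\FF_2$ now yields a suitable $b=\pm b_0$, the sign being negative exactly when $\infty\in T$.

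The space $V_2=V_0\perp\delta\langle a,b,-ab\rangle$ is a sum of four hyperbolic planes. Start with an even lattice in $V_2$, and adjoin isotropic elements of prime order of the discriminant form as long as possible. Each step amounts to solving a quadratic equation over $\FF_p$, or to at most $2^8$ trials if $p=2$. The resulting maximal even lattice is unimodular, since $V_2$ is split.

Diagonalize this lattice over $\QQ$ and replace the coefficients by their absolute values. This gives a positive form of determinant $1$, for which we compute an LLL-reduced basis. A basis vector of length less than $1$ is isotropic for the original form. If there is none, then all basis vectors have bounded length. In that case the original Gram matrix belongs to a fixed finite list, and a search finds an isotropic vector in bounded time. We split off a copy of $U$ and repeat. After four steps we have a totally isotropic $4$-space in $V_2$, and it meets $V_0$ non-trivially.
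\end{proof}

\subsection{Generators of the local groups}

We first recall the standard method for stabilizers in $p$-groups, compare \cite{Lu}. A \emph{polycyclic sequence} for a $p$-group is a list of generators $g_1,\dots,g_m$ in which each $\langle g_{j+1},\dots,g_m\rangle$ has index $p$ in $\langle g_j,\dots,g_m\rangle$.

\begin{lemma}\label{lem:pgroup}
Let a $p$-group $P$ with a polycyclic sequence of length $m$ act linearly on an abelian group $B$. Suppose we are given an invariant filtration $B=B_0\supset\dots\supset B_l=0$ with isomorphisms $B_i/B_{i+1}\cong\FF_p$. For $X,Y\in B$ one can find generators of the stabilizer of $X$, and an element mapping $X$ to $Y$ if there is one. The number of operations is polynomial in $m$, $l$ and $\log p$.
\end{lemma}

\begin{proof}
Suppose inductively that $P$ fixes $X$ modulo $B_i$ and that $Y\equiv X\bmod B_i$. Then $\chi(g)=gX-X$ is a homomorphism $P\to B_i/B_{i+1}$. If $\chi=0$, we only have to check whether $Y\equiv X\bmod B_{i+1}$. Otherwise let $j$ be maximal with $\chi(g_j)\neq0$. Applying a power of $g_j$ to $Y$ we achieve this congruence. We then replace $P$ by $\ker\chi$. A polycyclic sequence for it consists of the $g_kg_j^{-\chi(g_k)/\chi(g_j)}$ with $k<j$, followed by $g_{j+1},\dots,g_m$.
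\end{proof}

\begin{theorem}\label{teo:local}
Let $p\in S$ and $k>a=\ord_p\Delta$. The following can be done in time polynomial in $k$ and the length of the input.

(i) Compute, modulo $p^k$, elements of $\Gamma_p$ which generate its image in $\mathrm{GL}(L/p^kL)$.

(ii) Given an automorphism $\varphi$ of the group $D(L_p)$, decide whether it is induced by some $g\in\Orth(L_p)$, and if so compute such a $g$ modulo $p^k$.
\end{theorem}

\begin{proof}
\emph{Step 1: finite orthogonal groups.} For $0\leq i\leq a$ put
\[
\Lambda_i=L_p\cap p^iL_p^\vee,\qquad \Lambda_i^0=\{x\in\Lambda_i\mid q(x)\in p^i\ZZ_p\}.
\]
Then $\Lambda_i^0$ is a sublattice of index at most $2$ in $\Lambda_i$, and $p^{-i}q$ induces a quadratic form on $\Lambda_i^0/p\Lambda_i^0$. Let $Q_i$ be the quotient of this space by those zeros of the form which are orthogonal to everything. The radical of the bilinear form on $Q_i$ is zero, unless $p=2$ and it is spanned by one anisotropic vector. We obtain a homomorphism
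\[
\rho=(\rho_i):\Orth(L_p)\to\prod_i\Orth(Q_i).
\]

Decompose $Q_i$ into hyperbolic planes and an anisotropic space of dimension at most $2$. Let $\bar e,\bar f$ be the first hyperbolic pair, and define $u,v,\tau$ for it as before. For $g\in\Orth(Q_i)$ the isotropic vector $g\bar e$ is not in the radical. So after applying $\tau$ or some $v(x)$, its $\bar f$-coefficient is non-zero. A transvection $u(x)$ now moves it to a multiple of $\bar f$, and an isometry of the plane moves it to $\bar e$. One more transvection $u(x)$ restores $\bar f$, and we continue in the complement of the plane.

The orthogonal group of a non-degenerate plane is dihedral of order $2(p\pm1)$. After factoring $p\pm1$ we can find two reflections which generate it. Hence we can list $O(n^2)$ transvections and reflections which generate $\Orth(Q_i)$. We can also write any given element as a product of $O(n)$ transvections and reflections.

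\emph{Step 2: lifts.} A reflection of $Q_i$ lifts to $\sigma_y$, where $y\in\Lambda_i^0$ is any lift of its vector. A transvection lifts to $\exp(p^{-i}y\wedge x)$, where $x,y\in\Lambda_i^0$ are chosen by Hensel's lemma so that $y^2=(x,y)=0$. All these lifts have the form
\[
z\mapsto z+\sum_l p^{-i}(z,y_l)\,y_l',\qquad y_l,y_l'\in\Lambda_i^0.
\]
So they preserve $L_p$, and for $i=0$ they lie in $\tO(L_p)$. They change a vector of $\Lambda_j^0$ by an element of $\Lambda_i^0$ if $j<i$, and by an element of $p^{j-i}\Lambda_i^0$ if $j>i$. Such elements map to zero in $Q_j$. Thus $\rho$ is surjective, and we can compute preimages to any precision.

Next let $i\geq1$ and $x\in\Lambda_i^0$. Since $x/p^i\in L_p^\vee$, the action of $g\in\Orth(L_p)$ on $D(L_p)$ determines $gx$ modulo $p^iL_p$. Now $p^iL_p$ lies in $\Lambda_i^0$ and maps into the radical of $Q_i$. The remaining ambiguity in $Q_i$ is removed by $q(gx)=q(x)$. So $\rho_i(g)$ can be computed from the action of $g$ on $D(L_p)$. In particular $\rho(\tO(L_p))=\Orth(Q_0)$.

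\emph{Step 3: the kernel of $\rho$.} Let $F_i$ be the image of $\Lambda_i$ in $L/pL$, and put $F_{a+1}=0$. A Jordan splitting of $L_p$ shows that $F_i/F_{i+1}$ is the quotient of $\Lambda_i/p\Lambda_i$ by the radical of the bilinear form $p^{-i}(x,y)$. For odd $p$ this is $Q_i$. For $p=2$ the image $I$ of $\Lambda_i^0$ in $F_i/F_{i+1}$ has codimension at most $1$. Its radical $I'$ has dimension at most $1$, and $I/I'$ is a quotient of $Q_i$.

A line over $\FF_2$ has no non-trivial automorphism. So in both cases we have an explicit flag in $L/pL$ on whose factors $\ker\rho$ acts trivially. In a basis of $L_p$ adapted to this flag, $\ker\rho$ lies in the group $P$ of matrices which are upper unitriangular modulo $p$. Therefore $\Gamma_p$ is generated by $\Gamma_p\cap P$ and the lifts of Step 2. For the stable group we use only the lifts with $i=0$.

\emph{Step 4: the group $\Gamma_p\cap P$.} Put $k'=k+a+2$. Modulo $p^{k'}$ the group $P$ is a finite $p$-group. In terms of matrix units, a polycyclic sequence consists of the $1+e_{ij}$ with $i<j$, ordered by $j-i$, followed by all $1+p^le_{ij}$ for $l=1,\dots,k'-1$.

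This group acts by $(X,Y)\mapsto(g^{-T}Xg^{-1},gY)$ on pairs of matrices, with $X$ taken modulo $p^{k'}$ and $Y$ modulo $p^a$. Filtering by powers of $p$ and then by matrix entries gives a filtration as in Lemma \ref{lem:pgroup}. Let $A$ be the Gram matrix. An isometry is stable exactly when it fixes $Y=p^aA^{-1}$. So we compute the stabilizer of $(A,0)$ for the full group, and that of $(A,p^aA^{-1})$ for the stable group.

If $g$ fixes $A$ modulo $p^{k'}$, then its adjoint $g^*$ satisfies $g^*g\equiv1\bmod p^{k+2}$. The binomial series defines an isometry $g(g^*g)^{-1/2}$ of $L_p$ which is congruent to $g$ modulo $p^k$. So the stabilizer and $\Gamma_p\cap P$ agree modulo $p^k$. This proves (i).

\emph{Step 5: proof of (ii).} By Step 2, $\varphi$ prescribes $\rho_i(g)$ for $i\geq1$. If the prescribed maps are not isometries, there is no lift. Otherwise we compute $g_0\in\Orth(L_p)$ which induces them. If $\varphi$ has a lift $g$, then after multiplying by a stable isometry we have $\rho(g)=\rho(g_0)$, and so $g_0^{-1}g\in P$. It remains to look for an element of $P$ which fixes $A$ and acts on $p^aA^{-1}$ as $g_0^{-1}\varphi$ does. This is again Lemma \ref{lem:pgroup}, followed by the correction of Step 4.
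\end{proof}

\subsection{From local isometries to rational reflections}

\begin{lemma}\label{lem:rational}
There is a polynomially bounded $k$ with the following property. Given $p\in S$ and an element $g\in\Orth(L_p)$ modulo $p^k$, one can find in polynomial time at most $2n$ reflections of $V$ whose product lies in $gG_p$.
\end{lemma}

\begin{proof}
We work in the basis $(z_j)$, where the valuations of the entries of $g$ have a polynomial lower bound. Let $\epsilon$ be a diagonal matrix with entries $\epsilon_j=\pm1$, and let $D_j$ be the leading principal minors of $1-\epsilon g$, with $D_0=1$. The minor $D_j$ depends only on $\epsilon_1,\dots,\epsilon_j$, and its values for the two choices of $\epsilon_j$ add up to $2D_{j-1}$. So we can choose the signs one after another such that $\ord_pD_j\leq j$.

Put $g_0=\epsilon g$. Suppose that $g_{j-1}$ fixes $z_1,\dots,z_{j-1}$, and that $1-g_{j-1}$ is the Schur complement left by $j-1$ steps of Gaussian elimination on $1-g_0$, padded with zeros. Then $y_j=z_j-g_{j-1}z_j$ satisfies
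\[
y_j^2=2(z_j,y_j)=2z_j^2\,D_j/D_{j-1}\neq0.
\]
The isometry $g_j=\sigma_{y_j}g_{j-1}$ fixes $z_1,\dots,z_j$, so the $j$-th row of $1-g_j$ vanishes. Moreover $1-g_j$ differs from $1-g_{j-1}$ by a map whose image is spanned by the $j$-th column $y_j$. Hence $1-g_j$ is the next Schur complement. By induction $g=\epsilon\sigma_{y_1}\cdots\sigma_{y_n}$, and $\epsilon$ is a product of reflections $\sigma_{z_j}$.

The coordinates of $y_j$ are minors of $1-\epsilon g$ divided by $D_{j-1}$. The valuations of all the denominators $D_{j-1}$ and $y_j^2$ are polynomially bounded, independently of $g$. Apply the same formulas for the $y_j$ to an integer matrix congruent to $g$ modulo $p^k$. This gives rational vectors of polynomial length, and the product of the reflections loses only polynomially many $p$-adic digits.
\end{proof}

\subsection{Solution of the problem}

\begin{theorem}\label{teo:main}
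Let a lattice $L$ of signature $(r,s)$ with $r,s\geq2$ and $r+s\geq5$ be given by its Gram matrix. With a factoring oracle, each of the following can be done in expected time polynomial in the length of the input.

(i) Compute generators of $\Orth(L)$, $\tO(L)$, $\Orth^+(L)$ and $\tO^+(L)$.

(ii) Decide whether a given automorphism $\varphi$ of $D(L)$ is induced by an isometry of $L$, and if so compute one.

(iii) Given generators of a subgroup $\bar\Gamma$ of the image of $\Orth(L)$ in $\mathrm{Aut}(D(L))$, compute generators of the preimages of $\bar\Gamma$ in $\Orth(L)$ and in $\Orth^+(L)$.
\end{theorem}

\begin{proof}
We factor $M$, find $e$ by Lemma \ref{lem:iso}, and compute $f$ and a basis of $K$. We fix an anisotropic $w\in K$.

We shall use the following adjustment. Let $g=\omega t(\lambda')\tau^i$ be a rational normal form, and let $\lambda\in\QQ^*$ be such that $\lambda'/\lambda$ is a square in $\QQ_p$. Compute $\mu\in\QQ^*$ with $\mu^2\lambda/\lambda'\in1+M^{85}\ZZ_p$. By \eqref{eq:compare} and \eqref{eq:nu},
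\begin{equation}\label{eq:adjust}
\omega\,\nu(\mu w)\nu(w)\,t(\lambda)\tau^i\in gG_p.
\end{equation}

(i) For each $p\in S$, Theorem \ref{teo:local} and Lemma \ref{lem:rational} give polynomially many products of rational reflections which together with $G_p$ generate $\Gamma_p$. The group $G_p$ is normal in $\Gamma_p$, and it lies in $\ker\Theta$ by Lemma \ref{lem:level}. So we know $\Theta(\Gamma_p)$, and we obtain a basis of $\Sigma$ by linear algebra over $\FF_2$.

Since $|\Theta(\Gamma_p)|\leq16$, Schreier's lemma gives polynomially many products of rational reflections which together with $G_p$ generate $\Gamma_p\cap\ker\Theta$. We put them in normal form and apply \eqref{eq:adjust} with $\lambda=1$. After adding $\nu(w)^2$ we have the set $\Omega_p$. For each basis element $((-1)^i,\lambda)$ of $\Sigma$ we take a product of at most $4$ of our generators of $\Gamma_p$ with this local value of $\Theta$. Then \eqref{eq:adjust} gives the word $\omega_p$.

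These local data are rational and have polynomial length. So we can glue them and multiply out the resulting words in polynomial time. By Theorem \ref{teo:gen} we obtain generators of $\Gamma$. The subgroups of real spinor norm $1$ have index at most $2$, and Schreier's lemma applies once more.

(ii) If $\varphi$ has no lift at some $p\in S$, then the answer is negative. Otherwise Theorem \ref{teo:local} and Lemma \ref{lem:rational} give local lifts $g_p$ which are products of rational reflections. The value of $\Theta$ on a global lift is an element of $\Sigma_0$ which lies in $\Theta(\tO(L_p)g_p)$ for all $p\in S$. This is a system of affine linear equations over $\FF_2$. If it has no solution, then there is no lift.

If $((-1)^i,\lambda)$ is a solution, then as in (i) we find rational words $\omega_p$ with $\omega_pt(\lambda)\tau^i\in\tO(L_p)g_p$. We glue them to a word $\omega$. Since $\pi(E_p)\subset\tO(L_p)$, the isometry $\omega t(\lambda)\tau^i$ preserves $L$ and induces $\varphi$.

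(iii) Lift the generators of $\bar\Gamma$ by (ii) and add generators of $\tO(L)$. For the preimage in $\Orth^+(L)$ use Schreier's lemma.
\end{proof}

The Enriques groups $\Gamma_h^+$ are instances of (iii), with $L=N$.

\begin{remark}\rm
For a hyperbolic lattice of rank at least $5$, only \eqref{eq:E} is unavailable. So part (ii) still holds. The proof of Theorem \ref{teo:gen} shows that the algorithm in (i) then returns a subgroup with the same image as $\Gamma$ modulo every integer.
\end{remark}

\section{Lower bounds}

\subsection{Factoring is necessary}

\begin{theorem}\label{teo:factor}
Fix a signature of higher rank. Factoring integers reduces in deterministic polynomial time to computing generators of $\Orth(L)$ for lattices of this signature.
\end{theorem}

\begin{proof}
It suffices to split an odd integer $m>1$ which is not a prime power. Let $L$ be the sum of $U+\langle-2m\rangle$ and of copies of $\langle\pm1\rangle$, chosen to give the required signature. An isometry acts on $D(L)=\ZZ/2m$ as multiplication by some $c$ with $c^2\equiv1\bmod m$. By \cite[Theorem 1.14.2]{Ni}, applied to $U+\langle-2m\rangle$, every odd solution $c$ occurs. So some generator has $c\not\equiv\pm1\bmod m$, and then $\gcd(c-1,m)$ is a proper factor of $m$.
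\end{proof}

\subsection{The remaining signatures}

\begin{theorem}\label{teo:other}
Fix an indefinite signature which is not of higher rank. The bit length of a shortest list of matrices generating $\Orth(L)$ is not bounded by a polynomial in the bit length of the Gram matrix. For $n\geq3$ the same is true of the number of generators.
\end{theorem}

\begin{proof}
Up to sign, the signature is $(1,n-1)$ or $(2,2)$.

\emph{Signature $(1,n-1)$ with $n\geq4$.} Let $m$ be the product of the first $k$ odd primes and put
\[
L=U+\langle-m\rangle+\langle-m\rangle+(n-4)\langle-1\rangle.
\]
Its Gram matrix has length $O(k\log k)$. For each positive divisor $d$ of $m$ there are integers $a,b,j$ with $(m/d)(a^2+b^2)=1+2dj$, since every element of a prime field is a sum of two squares. The vector $y=(d,dj,a,b,0,\dots,0)$ satisfies $y^2=-d$ and $(y,L)\subset d\ZZ$. Hence $\sigma_y\in\Orth(L)$.

Let $\mathcal H_d$ be the set of hyperplanes in hyperbolic space which are orthogonal to vectors with these two properties. The sets $\mathcal H_d$ are locally finite, invariant under $\Orth(L)$ and pairwise disjoint. Fix a point $x$ on none of the hyperplanes. Let $\chi_d(g)\in\ZZ/2$ count the members of $\mathcal H_d$ which separate $x$ from $gx$. This is a homomorphism.

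A reflection $\sigma_y$ permutes the hyperplanes separating $x$ from $\sigma_yx$, and the only one of them that it can preserve is its own mirror. So for the vectors $y$ above, $\chi_d(\sigma_y)=1$ exactly when $y^2=-d$. Thus $\Orth(L)$ maps onto $(\ZZ/2)^{2^k}$ and needs at least $2^k$ generators.

\emph{Signatures $(2,2)$ and $(1,2)$.} Let $p$ be an odd prime and let $\mathcal O\subset M_2(\ZZ)$ be the order of matrices which are upper triangular modulo $p$. Let $L$ be $\mathcal O$ or its trace zero part, with $q=\det$. The kernel of $\Theta$ has index at most $16$ in $\Orth(L)$. It consists of maps $x\mapsto\alpha x\beta^{-1}$ with $\alpha,\beta\in\mathrm{SL}_2(\QQ)$, where $\alpha=\beta$ in the ternary case.

The order $\mathcal O$ is the left order of $L$ in the first case, and the ring generated by $L$ in the second. So $\alpha$ normalizes $\mathcal O$, which means $\alpha\in\Gamma_0(p)$. Hence the kernel of $\Theta$ maps onto $\Gamma_0(p)/\pm1$. This is a free product of cyclic groups with Euler characteristic $-(p+1)/6$, so it needs more than $p/6$ generators. By Schreier's lemma $\Orth(L)$ needs more than $p/96$.

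\emph{Signature $(1,1)$.} This is the familiar behaviour of Pell's equation, compare \cite{La}. Take $L=\langle1\rangle+\langle-5^{2k+1}\rangle$. Its group is infinite, so some generator is not diagonal. The first column of this generator solves $x^2-5(5^ky)^2=1$ with $y\neq0$. Then $2\cdot5^k|y|$ is a Fibonacci number $F_j$. Since $5^k\mid F_j$ forces $5^k\mid j$, the number of digits of $x$ is at least a constant times $5^k$.
\end{proof}

\subsection{The exponent in the height bound}

\begin{theorem}\label{teo:heightlower}
Let $n\geq6$ be even. There are $c_n>0$ and Gram matrices of signature $(2,n-2)$ and of arbitrarily large height $H$ for which every generating set of $\Orth(L)$ contains a matrix with an entry of absolute value at least $c_nH^{n/4}$.
\end{theorem}

\begin{proof}
Let $n=2m$. We take the sum of two copies of Kneser's form (see the addendum to \cite{Ca})
\[
y_1^2-y_2^2-\dots-y_m^2,\qquad y_1=x_1,\quad y_j=x_j-Tx_{j-1},
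\]
where $T$ is a large integer. In the coordinates $x$ the height is $T^2+1$. In the coordinates $y$ the lattice does not depend on $T$, and we measure lengths there.

Let $Z$ be the maximal negative definite subspace on which both coordinates $y_1$ vanish. Let $b_1,\dots,b_{n-2}$ be the basis vectors belonging to $x_1,\dots,x_{m-1}$ in the two copies. As $T\to\infty$, the vectors $b_j/T$ tend to an orthonormal basis of $Z$. So their span $Z_T$ tends to $Z$.

Suppose that, along a sequence $T\to\infty$, we have isometries $g_T$ whose entries in the coordinates $x$ are $o(T^m)$. Put $z=g_Tb_j/T$. From $x_m=T^{m-1}y_1+\dots+y_m$ we see that both coordinates $y_1$ of $z$ are $o(1)+O(|z|/T)$. Since $z^2\to-1$, the vector $z$ stays bounded and these two coordinates tend to $0$. The Gram matrix of the vectors $g_Tb_j/T$ tends to $-1$, and hence $g_TZ_T\to Z$.

The group $\Orth(L)$ acts properly discontinuously on the maximal negative definite subspaces, so $g_TZ=Z$ for large $T$. It follows that for some $c>0$ and all large $T$, every isometry with entries at most $cT^m$ stabilizes $Z$. This stabilizer is finite, whereas $\Orth(L)$ is infinite.
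\end{proof}

\subsection{Relationship with earlier work}\label{subsec:earlier}

The algorithms of \cite{DH} and of Dawes \cite{Da} aim at practical computations and also determine orbits. Ours concerns the worst case and has not been implemented.

Kneser \cite{Kn} used the congruence subgroup property to prove generation by reflections under local conditions on $L$, and generation by transvections under such conditions is treated in \cite{GHS}. Lubotzky and Slutsky \cite{LS} combined it with unipotent generators to bound the \emph{number} of generators of a non-uniform lattice in a fixed simple Lie group of higher rank. We follow the same strategy. What has to be added for an algorithm is the uniform level in Lemma \ref{lem:level} and the control of bit lengths as the rank grows.

Lemma \ref{lem:glue} is a quantitative form of the usual proof of strong approximation for isotropic groups. The spaces $Q_i$ appear in the work of Gan and Yu \cite{GY} and of Cho \cite{Ch}. Brandhorst and Veniani \cite{BV} compute generators of the orthogonal groups of discriminant forms by Hensel lifting. The obstruction in Theorem \ref{teo:main}(ii) is that of Miranda and Morrison \cite{MM}, and our contribution there is the construction of the lift. Approximation of $p$-adic isometries by rational reflections is also used in \cite[Appendix A]{BKM}. Elimination with a choice of signs, as in Lemma \ref{lem:rational}, is known over the reals from numerical linear algebra \cite{Ba}.

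\end{document}
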